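\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=(\alph*)}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb F_2}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\BAut}{\mathrm{BAut}}
\newcommand{\Arf}{\mathrm{Arf}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\HH}{\mathbb H}
\newcommand{\bt}{\bar\theta}

\begin{document}

\begin{center}
{\LARGE Smooth Structures on\\[1mm] Simply Connected H-Spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
This article proves that every simply connected, homotopy associative finite
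H-space is homotopy equivalent to a closed parallelizable smooth manifold. This
settles, for these H-spaces, the case of dimension $4k+2$ left open by Browder
in 1962. The conclusion also holds if only the mod~$2$ Pontryagin ring is
associative, except possibly in the dimensions $2^k-2$ with $k\geq 8$.

The Kervaire obstruction is computed from a single sphere of translations.
No classifying space is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

By a \emph{finite H-space} we mean a connected finite CW complex $X$ with a
multiplication that has a unit $e$. Browder showed that $X$ satisfies Poincar\'e
duality \cite{Br61}, and we call the degree $N$ of the fundamental class the
\emph{dimension} of $X$. Whether $X$ is always homotopy equivalent to a closed
smooth manifold is one of the questions with which surgery theory began.

In \cite{Br62}, Browder answered it for simply connected $X$ with
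$N\not\equiv2\pmod 4$. For $N\equiv2\pmod4$, surgery gives a topological
manifold, and a Kervaire invariant obstructs the existence of a smooth one.
Pedersen \cite{Pe} smoothed families of H-spaces obtained by mixing homotopy
types. Cappell and Weinberger \cite{CW} constructed topological manifolds for
several classes of fundamental groups. The strongest general result on smooth
structures that we know of is due to Bauer, Kitchloo, Notbohm and Pedersen
\cite{BKNP}: finite \emph{loop spaces} are homotopy equivalent to parallelizable
manifolds. Their proof uses maximal tori of $p$-compact groups, so it depends on
a classifying space. Homotopy associative finite H-spaces need not be loop
spaces \cite{Za}.

We prove the following, as Theorem~\ref{main}. A simply connected finite H-space
$X$ of dimension $N$ is homotopy equivalent to a closed parallelizable smooth
manifold in each of these cases:
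\begin{enumerate}
\item $X$ is homotopy associative.
\item The ring $H_*(X;\FF)$ is associative, and $N$ is not of the form $2^k-2$
with $k\geq8$.
\end{enumerate}
Associativity of $H_*(X;\FF)$ is the usual hypothesis in the mod~$2$ structure
theory of finite H-spaces. We do not settle the question for arbitrary finite
H-spaces. The remaining cases are listed in the conclusion.

Our starting point is an idea from Cherubini's work on modal homotopy type
theory \cite[Sections 3.1 and 4.1]{Ch}. There, a type is called
\emph{homogeneous} if it has a family of self-equivalences moving a base point
to every other point. This family, with no group law, suffices to trivialize the
formal disk bundle. Bundles are then described by maps to a classifying type
$\BAut$, with dependent sums as total spaces. An H-space is homogeneous in this
sense, and the same transport argument trivializes its Spivak fibration.

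The Kervaire obstruction needs more than this trivialization, so we use the
translations a second time. Restricting them to a lowest cell $S^a\to X$ gives a
map $S^{a+1}\to\BAut(X)$, and hence a bundle $E\to S^{a+1}$ with fiber $X$. The
fiber is homologous to zero mod~$2$ in $E$. This turns the quadratic form of
$X$, which is a secondary operation, into characteristic numbers of $E$. For the
intuition, one may think of a Lie group with a subgroup $S^3$. The classes
coming from the quotient make up half of the cohomology, and the quadratic form
should vanish on them. In general there is no quotient, and in one congruence
class of dimensions we have to use the other half instead.

\subsection*{Content}
\begin{itemize}
\item In \ref{surgery} we reduce the problem to the vanishing of an Arf invariant.
\item The triviality of the Spivak fibration, and a refinement for homotopy
associative H-spaces, are shown in \ref{triviality}.
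\item In \ref{wang} we split the cohomology of $X$ into two Lagrangians $L$ and $xL$.
\item Our tool for computing the quadratic form is constructed in \ref{evaluation}.
\item In \ref{first} and \ref{second} we show that the form vanishes on $L$ or
on $xL$, depending on the dimension. The theorem follows in \ref{main}.
\end{itemize}

\subsection*{Sources of ideas}
Killing a surgery obstruction with the help of a small subgroup is the strategy
of \cite{Pe} and \cite{BKNP}. Computing the Kervaire form on a Lagrangian by Wu
classes goes back to Browder \cite{Br69}. Its description by a secondary
operation, which we use in Section~\ref{sec-second}, follows Brown and Peterson
\cite{BP}. The argument with the projective plane in \ref{middle} is a special
case of a method of Thomas \cite{Th}.

\section{Poincar\'e complexes and H-spaces}

\subsection{Terminology and notation}

Cohomology has coefficients in $\FF$. We write $\int_Yc$ for the value of $c$ on
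the fundamental class of a Poincar\'e complex $Y$. The space $K(\FF,n)$ is
denoted by $K_n$, its fundamental class by $\iota_n$, and the
Eilenberg--Mac\,Lane spectrum by $\HH$. Pointed spaces are identified with their
suspension spectra when we speak of stable maps.

We write $\cA$ for the Steenrod algebra, $\bar\cA$ for its augmentation ideal,
$\chi$ for its conjugation, and $\chi^k:=\chi(\Sq^k)$. The Cartan formula gives
\begin{equation}\label{cartan}
c\cdot\Sq^kc'=\sum_{j=0}^k\Sq^j\bigl(\chi^{k-j}c\cdot c'\bigr).
\end{equation}
A \emph{Lagrangian} of a nondegenerate bilinear form is an isotropic subspace of
half the dimension. A quadratic form that vanishes on a Lagrangian has Arf
invariant zero.

\subsection{Preliminaries from surgery theory}

Stable spherical fibrations are normalized to have dimension zero. A Poincar\'e
complex $Y$ of dimension $d$ has a Spivak fibration $\nu$ and a stable map
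$S^d\to Y^\nu$ of degree one to its Thom spectrum \cite{Sp}.

The \emph{Wu classes} of a stable spherical fibration with Thom class $U$ are
defined by $\chi^kU=v_kU$. They are universal polynomials in the
Stiefel--Whitney classes, and $v_k$ is decomposable unless $k$ is a power of $2$
(see \cite{Br69}). For the Spivak fibration we have $\int_Y\Sq^kc=\int_Yv_kc$.

Let $\cE\to\BAut(X)$ be the universal fibration with fiber $X$. Its total space
classifies pointed spaces $(Y,y)$ with $Y\simeq X$, so its loop space is the
space $\Aut_*(X)$ of pointed self-equivalences. We need the naturality of the
Spivak fibration in the following form.

\begin{theorem}[\cite{Go}, \cite{Kl}]\label{spivak}
Let $X$ be a simply connected finite Poincar\'e complex of dimension $N$. There
is a stable spherical fibration on $\cE$ whose restriction to the fiber is the
Spivak fibration of $X$, and which has the following property. If $E\to S^k$,
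$k\geq2$, is a fibration with fiber $X$, then $E$ is a Poincar\'e complex of
dimension $N+k$, and its Spivak fibration is the pullback along $E\to\cE$.
\end{theorem}

The group $\pi^s_{2m}(K_m)$ has order two. It is detected by a functional
operation: if a cell is attached to $K_m$ along $\gamma$, then $\Sq^{m+1}\iota_m$
is $\gamma$ times the class of this cell \cite{Br69,Bro}.

\begin{definition}
A \emph{framing} of a Poincar\'e complex $X$ of dimension $N$ is a stable map
$\rho\colon S^N\to X_+$ of degree $\pm1$. If $N=2m$, its \emph{quadratic form} is
\[
q_\rho\colon H^m(X)\to\pi^s_{2m}(K_m)=\FF,\qquad q_\rho(v):=v\circ\rho .
\]
\end{definition}

This form satisfies $q_\rho(v+v')=q_\rho(v)+q_\rho(v')+\int_Xvv'$ \cite{Bro}.

\begin{lemma}\label{surgery}
Let $X$ be a simply connected finite Poincar\'e complex of dimension $N\geq5$
with a framing $\rho$. Then $X$ is homotopy equivalent to a closed stably
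parallelizable smooth manifold in each of the following cases:
\begin{enumerate}
\item $N$ is odd, or $4\mid N$ and $X$ has signature zero.
\item $N\equiv2\pmod4$ and $\Arf(q_\rho)=0$.
\item $N\in\{6,14,30,62,126\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By transversality, $\rho$ gives a stably framed manifold $M$ and a normal map
$f\colon M\to X$ of degree one, covered by a map to the trivial bundle. By
\cite{Br72}, it suffices to make the surgery obstruction of $f$ vanish. Since
$M$ has signature zero, this proves (a).

Let $N=2m$ with $m$ odd. The form of $M$ is the orthogonal sum of $q_\rho$ and
the form on the surgery kernel. So the obstruction is the sum of $\Arf(q_\rho)$
and the Kervaire invariant of $[M]\in\pi_N^s$. We may add any $\alpha\in\pi_N^s$
to $\rho$ at the base point of $X$. This adds $\alpha$ to $[M]$ and does not
change $q_\rho$. In case (b), take $\alpha=-[M]$. In case (c), elements of
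Kervaire invariant one exist \cite{Br69,BJM,LWX}, so we can give $[M]$ either
Kervaire invariant.
\end{proof}

\subsection{H-spaces}

Let $X$ be a simply connected finite H-space. We use the following classical
facts \cite{Br61,MM}. The space $X$ is a Poincar\'e complex. Its rational
cohomology is an exterior algebra on generators of odd degree. The algebra
$H^*(X)$ is a tensor product of algebras $\FF[x_i]/(x_i^{h_i})$, where each
$h_i$ is a power of $2$. A nonzero primitive class of odd degree is
indecomposable.

We also need two deeper results. We write $Q^k$ for the indecomposables of
$H^*(X)$ in degree $k$.

\begin{theorem}\label{lin}
Assume that $X$ is not contractible and that $H_*(X;\FF)$ is associative.
\begin{enumerate}
\item (Lin \cite{Li}) For $r\geq0$ and $k>0$ we have
$Q^{2^r+2^{r+1}k-1}=\Sq^{2^rk}Q^{2^r+2^rk-1}$. In particular, $Q^k=0$ for even
$k$, and $Q^9=\Sq^4Q^5$.
\item (Lin \cite{Li}, Lin and Williams \cite{LW}) The least $a>0$ with
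$H^a(X)\neq0$ is $3$ or $7$.
\end{enumerate}
\end{theorem}

\section{A basis for computing the quadratic form}

\subsection{Translations}

Let $X$ be a simply connected finite H-space with strict unit $e$. The
translations $t_y(y'):=yy'$ are homotopy equivalences with $t_y(e)=y$. Any sphere
of translations defines a bundle.

\begin{definition}
Let $u\colon S^a\to X$ be a pointed map, $a\geq1$. Write $S:=S^{a+1}$ as the union
of two hemispheres $D$ and $D'$. Let $E$ be obtained from $D\times X$ and
$D'\times X$ by gluing $(s,y)\in\partial D'\times X$ to
$(s,u(s)y)\in\partial D\times X$. We call the projection $p\colon E\to S$ the
\emph{translation bundle} of $u$.
\end{definition}

Up to equivalence, this is the fibration classified by the map $S\to\BAut(X)$
adjoint to $s\mapsto t_{u(s)}$. Part (a) of the next theorem is due to Browder and
Spanier \cite{BS}. The proof we give is the transport argument of \cite{Ch}.

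\begin{theorem}\label{triviality}
\begin{enumerate}
\item The Spivak fibration of $X$ is trivial.
\item If $X$ is homotopy associative, the Spivak fibration of $E$ is trivial.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{spivak} it suffices to show that the maps from $X$ and $E$ to $\cE$ are
null-homotopic.

(a) The map sends $y$ to $(X,y)$. The equivalences $t_y\colon(X,e)\to(X,y)$ are a
null-homotopy.

(b) Use the null-homotopy from (a) on both $D\times X$ and $D'\times X$. The two
differ on the overlap by the map
\[
S^a\times X\to\Aut_*(X),\qquad(s,y)\mapsto t_{u(s)y}^{-1}\,t_{u(s)}\,t_y .
\]
By homotopy associativity, this map becomes null-homotopic in $\Aut(X)$. The
inclusion $\Aut_*(X)\to\Aut(X)$ has the homotopy retraction
$f\mapsto t_{f(e)}^{-1}f$. So the map is already null-homotopic in $\Aut_*(X)$, and
the two null-homotopies can be glued.
\end{proof}

\subsection{The cohomology of the translation bundle}

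From here until the end of Section~\ref{sec-second}, we assume that $X$ is not
contractible and that $H_*(X;\FF)$ is associative. Let $a\in\{3,7\}$ be as in
\ref{lin}, and put
\[
b:=(a+1)/2\in\{2,4\}.
\]
By the Hurewicz theorem at the prime $2$, there are $u\colon S^a\to X$ and
$x\in H^a(X)$ such that $u^*x$ is the generator $\sigma$ of $H^a(S^a)$. We fix
them, and let $E$ be the translation bundle of $u$. The class $x$ is primitive
for reasons of degree. By \ref{lin}\,(a),
\begin{equation}\label{small}
\Sq^ix=0\quad\text{for }0<i<b,
\end{equation}
since $H^4(X)=0$ if $a=3$, and $H^8(X)=H^9(X)=H^{10}(X)=0$ if $a=7$.

\begin{definition}
The map $\partial\colon H^k(X)\to H^{k-a}(X)$ is defined by requiring that the
pullback of $c$ along $(s,y)\mapsto u(s)y$ is $1\times c+\sigma\times\partial c$.
We put $L:=\ker\partial$.
\end{definition}

The map $\partial$ is a derivation, it commutes with Steenrod operations, and
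$\partial x=1$. So $L$ is a subring closed under Steenrod operations. It contains
$x^2$ and $\bar\cA x$.

\begin{lemma}\label{wang}
\begin{enumerate}
\item $L=\operatorname{im}\partial$ and $H^*(X)=L\oplus xL$.
\item $\int_X$ vanishes on $L$.
\item If $N=2m$, then $L^m$ and $xL^{m-a}$ are Lagrangians of $H^m(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\partial$ is dual to left multiplication by the class
$[u]\in H_a(X;\FF)$. The class $[u]^2$ is primitive, and it vanishes because
$Q^{2a}=0$. By associativity, $\partial^2=0$. Now (a) follows from
$c=\partial(xc)+x\partial c$. We get (b) from $L^N=\partial H^{N+a}(X)=0$. The two
subspaces in (c) are complementary, and they are isotropic because $L$ is a
subring containing $x^2$.
\end{proof}

Let $i\colon X\to D\times X\subset E$ be a fiber inclusion, and let
\[
B:=E/(D\times X)\simeq\Sigma^{a+1}X_+ .
\]
For $c\in H^*(X)$ we write $\theta c$ for the corresponding class in
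$\tilde H^*(B)=H^*(E,X)$, and also for its image in $H^*(E)$. The connecting map
of the pair $(E,X)$ is $c\mapsto\theta\partial c$. Hence $i^*$ has image $L$ and
kernel $\theta H^*(X)$, and $\theta c$ vanishes in $H^*(E)$ exactly if $c\in L$.
The product of two classes of the form $\theta c$ is zero, and
$\int_E\theta c\cdot c'=\int_Xc\cdot i^*c'$.

In particular, the generator $\theta$ of $H^{a+1}(S)$ pulls back to zero in $E$.
We record this in a space. Let $C$ be the mapping cone of $p\colon E_+\to S$, and
let $\delta\colon C\to\Sigma E_+$ be the collapse map. Then $\delta^*$ is
injective, and it is bijective in degrees above $a+1$. The fiber over the base
point of $S$ gives a map $\Sigma X_+\to C$. Since $x$ transgresses to $\theta$,
there is a class
\[
\bt\in H^{2b}(C)
\]
that restricts to $\theta$ on $S$ and to the suspension of $x$ on $\Sigma X_+$. As
$S$ is simply connected, we are free to move its base point.

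\begin{definition}
For homogeneous $\psi\in\bar\cA$, let $z(\psi)\in H^{a+|\psi|}(E)$ be the class with
$\delta^*z(\psi)=\psi\bt$. We put $z_k:=z(\Sq^k)$.
\end{definition}

We have $i^*z(\psi)=\psi x$ and $\psi'z(\psi)=z(\psi'\psi)$. Also $z_k=0$ for
$k>2b$. Very few of the classes $z(\chi^k)$ are nonzero.

\begin{lemma}\label{sparse}
Let $k>0$.
\begin{enumerate}
\item $z_k=0$ for $k<b$.
\item $z(\chi^k)=0$ unless $k\equiv b\pmod{2b}$ or $k=2b$. Moreover,
$z(\chi^{2b})\in\theta H^*(X)$.
\item $\chi^kx=0$ unless $k=b(2^j-1)$ for some $j$. The classes
$s_j:=\chi^{b(2^j-1)}x$ satisfy $s_0=x$ and $s_j=\Sq^{2^{j-1}b}s_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{small} we have $z_k=\theta c$ with $c\in H^{k-1}(X)$. Since $k-1<a$,
the class $c$ lies in $L$. So $\theta c=0$.

(b) and (c). Suppose that $b\nmid k$. By the Adem relations, $\Sq^k$ lies in the
right ideal generated by the $\Sq^r$ with $0<r<b$. So $\chi^k\bt=0$ by (a).

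Now let $b\mid k$. Let $T_d$ be the sum of those Milnor basis elements
$\Sq(r_1,r_2,\dots)$ of degree $k$ for which $\sum_s2^{s-1}r_s=d$. Davis' formula
\cite{Da} says
\[
\Sq^r\chi^{k-r}=\sum_d\binom dr T_d\qquad(0\leq r\leq k).
\]
The terms of $T_d$ have excess $2d-k$. So $T_d\bt$ can only be nonzero for the $b$
consecutive integers $d$ with $k/2<d\leq k/2+b$. For $0<r<b$, the left hand side
kills $\bt$, and $\binom dr$ mod $2$ depends only on $d$ mod $b$. The matrix
$\bigl(\binom dr\bigr)_{0<d,r<b}$ is unitriangular. Hence $T_d\bt=0$ unless $d$ is
the multiple $d_0$ of $b$ in this range. Comparing the cases $r=0$ and $r=d_0$
gives $\chi^k\bt=\Sq^{d_0}\chi^{k-d_0}\bt$, that is,
\[
\chi^k\bt=
\begin{cases}
(\chi^{k/2-b}\bt)^2&\text{if }k\equiv0\pmod{2b},\\
\Sq^{(k+b)/2}\chi^{(k-b)/2}\bt&\text{if }k\equiv b\pmod{2b}.
\end{cases}
\]
The square restricts to zero on $\Sigma X_+$. For $k>2b$ it vanishes in $C$, being
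the square of a class from $\Sigma E_+$. This proves (b). Restricting to
$\Sigma X_+$ and using induction on $k$ proves (c).
\end{proof}

\subsection{Evaluating functional operations}

Let $\nu$ be the Spivak fibration of $E$. By \ref{spivak} and
\ref{triviality}\,(a), it is trivial over $D\times X$. Choosing a trivialization
there exhibits $\nu$ as the pullback of a fibration $\nu'$ over $B$. If $X$ is
homotopy associative, we use \ref{triviality}\,(b) to take $\nu'$ trivial.

Let $R$ be the Thom spectrum of $\nu'$, with Thom class $U$ and Wu classes
$v_k\in H^k(B)$. The base point of $B$ gives a map $\eta\colon S^0\to R$. Since $B$
is an $a$-connected suspension, we have
\begin{equation}\label{wu}
\begin{gathered}
\Sq^rU=0\quad\text{for }0<r<2b,\\
v_k=0\quad\text{for }k>0\text{, unless $k\geq2b$ is a power of $2$.}
\end{gathered}
\end{equation}

\begin{definition}\label{rho}
The framing $\rho$ of $X$ is the desuspension of
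\[
S^{N+a+1}\longrightarrow E^\nu\longrightarrow(D/\partial D)\wedge X_+ ,
\]
where the second map collapses the part over $D'$ and uses the chosen
trivialization. We write $q:=q_\rho$ if $N$ is even.
\end{definition}

Let $\Gamma$ be the mapping cone of $i\rho\colon S^N\to E_+$. By \ref{wang}\,(b),
$i\rho$ is zero in homology. So the new cell gives a nonzero class
$\omega\in H^{N+1}(\Gamma)$, and $H^k(\Gamma)\cong H^k(E)$ for $k\leq N$. Since
$i\rho$ factors through $D\times X$, the collapse $E_+\to B$ extends to $\Gamma$ by
the constant map on the new cell. We write $(\theta c)_\Gamma$ for the pullback of
$\theta c$ along this extension.

The following lemma relates $\Gamma$ to integration over $E$. We omit suspension
isomorphisms from the notation.

\begin{lemma}\label{evaluation}
There is a stable map $h\colon\Sigma^{a+1}\Gamma\to C\wedge E_+\wedge R$ with the
following properties.
\begin{enumerate}
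\item On $\Sigma^{a+1}E_+$, it is the smash product of $S\to C$, the identity and
$\eta$.
\item Let $z,c\in H^*(E)$ and $c'\in H^*(B)$ have total degree $N+a+1$. Then
\[
h^*(\delta^*z\otimes c\otimes c'U)=\Bigl(\int_Ezcc'\Bigr)\omega .
\]
\item For $c\in H^{N-a}(X)$ we have
\[
h^*(\bt\otimes\theta c\otimes U)=(\theta c)_\Gamma+\Bigl(\int_Xxc\Bigr)\omega .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Deform $p$ to the map $E_+\to D/\partial D=S$ that collapses $D'\times X$. The Thom
diagonal gives
\[
\Psi\colon S^{N+a+1}\longrightarrow E^\nu\longrightarrow E_+\wedge E_+\wedge R .
\]
Only points over $D$ contribute to $(p\wedge1\wedge1)\Psi$, and over $D$ the map to
$B$ is constant. So $(p\wedge1\wedge1)\Psi$ is homotopic to
$\Sigma^{a+1}(i\rho)\wedge\eta$, by a homotopy whose $E$-coordinate stays in
$D\times X$. Let $h$ be the induced map of mapping cones. Then (a) holds, and $h$
induces $\Sigma\Psi$ on the quotients by $\Sigma^{a+1}E_+$ and
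$S\wedge E_+\wedge R$. This gives (b).

For (c), compose $h$ with the collapse $E_+\to B$ in the middle factor. Now only
points over $D'$ contribute to the map on the new cell, and $p$ is constant on
these. So the composite is a sum of two maps. The first is the smash product of
$S\to C$, the map $\Gamma\to B$ and $\eta$. It contributes $(\theta c)_\Gamma$. The
second is
\[
\Sigma^{a+1}\Gamma\to S^{N+a+2}\to\Sigma E^\nu\to
\Sigma(D'\times X)_+\wedge B\wedge R\to C\wedge B\wedge R .
\]
The class $\bt$ restricts to the suspension of $x$ on $\Sigma(D'\times X)_+$. So the
second map contributes $\int_E\theta(xc)=\int_Xxc$ times $\omega$.
\end{proof}

\section{Manifold structures on H-spaces}

In the first two subsections we assume that $N=2m$, where $m$ is odd and $m>a$.

\subsection{Invariant classes}

The classes in $L$ extend to $E$. This allows us to compute $q$ on them directly.

\begin{proposition}\label{first}
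Assume that $v_{m+1}=0$ in $H^*(B)$ and that $m+1\not\equiv b\pmod{2b}$. Then $q$
vanishes on $L^m$.
\end{proposition}

\begin{proof}
Let $l\in L^m$, and let $\hat l\in H^m(E)=H^m(\Gamma)$ be an extension. By the
description of $\pi^s_{2m}(K_m)$, we have $\Sq^{m+1}\hat l=q(l)\,\omega$ in
$H^{N+1}(\Gamma)$.

In $H^*(E)$ we have $\Sq^{m+1}\hat l=0$. So \eqref{cartan} gives
\[
0=\sum_{j=0}^{m+1}\Sq^j\bigl(\chi^{m+1-j}(\bt\otimes U)\cdot\hat l\,\bigr)
\quad\text{in }H^*(C\wedge E_+\wedge R).
\]
We apply $h^*$. The term $j=m+1$ gives $q(l)\,\omega$. For $0<j\leq m$, the pullback
of $\chi^{m+1-j}(\bt\otimes U)\cdot\hat l$ vanishes on $E$ by \ref{evaluation}\,(a).
Its degree is at most $N$, so it vanishes on $\Gamma$. The term $j=0$ is
\[
\sum_{k=0}^m\chi^{m+1-k}\bt\otimes\hat l\otimes v_kU,
\]
because $v_{m+1}=0$. So \ref{evaluation}\,(b) yields
\[
q(l)=\sum_{k=0}^m\int_Ez(\chi^{m+1-k})\,v_k\,\hat l .
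\]
By \eqref{wu}, only multiples $k$ of $2b$ contribute, and for these
$m+1-k\not\equiv b\pmod{2b}$. By \ref{sparse}\,(b), the only term that can be
nonzero is the one with $m+1-k=2b$. As $m>a$, this $k$ is positive. So
$z(\chi^{2b})$ and $v_k$ both lie in $\theta H^*(X)$, and their product is zero.
\end{proof}

\subsection{Multiples of $x$}\label{sec-second}

It remains to treat the case $m+1\equiv b\pmod{2b}$. We put $n:=m-a$, so that
$n\equiv b\pmod{2b}$, and we assume $n>a$ in this subsection. Note that $m+1$ is not
a power of $2$, so $v_{m+1}=0$.

We will show that $q$ vanishes on $xL^n$. One term in the computation is controlled
by the following lemma.

\begin{lemma}\label{middle}
We have $\chi^nx=0$.
\end{lemma}

\begin{proof}
Suppose not. By \ref{sparse}\,(c), we have $n=b(2^j-1)$ with $j\geq2$, and
$s_0,\dots,s_j$ are nonzero. They are primitive, of odd degrees
$|s_r|=2^rb+b-1$, so they are indecomposable. The dimension is
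$N=\sum(h_i-1)|x_i|$, in the notation of Section~2.3. Hence
\[
N-\sum_{r=0}^j|s_r|=b-(j-1)(b-1)
\]
is a sum of degrees of generators, so it is zero or at least $a$. This forces
$b=2$ and $j=3$. Then $H^*(X)$ is an exterior algebra on the primitive classes
$s_0,\dots,s_3$, of degrees $3,5,9,17$. In particular it vanishes in degrees $15$,
$16$, $18$ and $33$.

Let $P$ be the projective plane of $X$. There is an exact sequence, compatible with
Steenrod operations,
\[
\tilde H^k(X)\xrightarrow{\ \bar\mu\ }\tilde H^k(X\wedge X)\xrightarrow{\ \lambda\ }
\tilde H^{k+2}(P)\longrightarrow\tilde H^{k+1}(X)\xrightarrow{\ \bar\mu\ }\cdots,
\]
where $\bar\mu$ is the reduced coproduct. The class $s_3$ lifts to some
$\bar s\in H^{18}(P)$, and $\bar s^2=\lambda(s_3\otimes s_3)$ \cite{BT}. By exactness,
$\Sq^{16}\bar s=\lambda(d)$ and $\Sq^1\bar s=\lambda(d')$ for some $d,d'$. We have
$\Sq^{17}d'=(d')^2=0$ and $\Sq^{18}=\Sq^2\Sq^{16}+\Sq^{17}\Sq^1$. So
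$s_3\otimes s_3+\Sq^2d$ lies in $\bar\mu H^{34}(X)$.

Now compare the components in $H^{17}(X)\otimes H^{17}(X)$. The component of
$\Sq^2d$ is zero, since $H^{15}(X)=H^{16}(X)=0$. The component of
$\bar\mu(s_0s_1s_2s_3)$ is $s_3\otimes s_0s_1s_2+s_0s_1s_2\otimes s_3$. So
$s_3\otimes s_3$ cannot occur, a contradiction.
\end{proof}

The classes in $xL$ do not extend to $E$, but their high Steenrod squares do. To
use this, we factor $\Sq^{m+1}$. Put $k:=n+b$, a multiple of $2b$. The Adem
relations give
\[
\Sq^{m+1}=\sum_r\Sq^r\beta_r ,
\]
where $r$ runs over the powers of $2$ up to $b$, and
\begin{align*}
b=2:&\qquad\beta_2=\Sq^k,\quad\beta_1=\Sq^k\Sq^1,\\
b=4:&\qquad\beta_4=\Sq^k,\quad\beta_2=\Sq^k\Sq^2,\quad
\beta_1=\Sq^k\Sq^3+\Sq^{k+2}\Sq^1 .
\end{align*}
Every $\beta_r$ vanishes on classes of degree $n$, by instability.

\begin{definition}
Let $G:=\bigoplus_r\Sigma^{N+1-r}\HH$, with $r$ as above. Let $F$ be the fiber of
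$(\Sq^r)_r\colon G\to\Sigma^{N+1}\HH$, and let $j\colon\Sigma^N\HH\to F$ be the
connecting map.
\end{definition}

Since $\pi_{N+1}G=0$, the map $j$ is injective on $\pi_N$. Since
$\Sq^{m+1}\iota_m=0$, the class $(\beta_r\iota_m)_r$ lifts to a stable map
$\varphi\colon K_m\to F$. For a pointed space $Y$ and $v\in\tilde H^m(Y)$, we write
$\varphi(v)\in F^0(Y)$ for the composite with $v$.

\begin{lemma}\label{phi}
The lift $\varphi$ can be chosen such that the following hold.
\begin{enumerate}
\item $\varphi(v)\circ\rho=j(q(v))$ for $v\in H^m(X)$.
\item There is $\varepsilon\in\FF$ such that always
$\varphi(v+v')=\varphi(v)+\varphi(v')+\varepsilon\,j(vv')$.
\item $\varphi(w)=0$, where $w\in H^m(\Sigma^aK_n)$ is the suspension of $\iota_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) hold for every lift. Part (a) restates the detection of
$\pi^s_{2m}(K_m)$ by $\Sq^{m+1}$. For (b), consider the universal example
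$K_m\times K_m$. The defect of additivity comes from $F^0(K_m\wedge K_m)$, and it
maps to zero in $G^0(K_m\wedge K_m)$. So it is the image under $j$ of a class in
$H^N(K_m\wedge K_m)=\{0,\iota_m\otimes\iota_m\}$.

(c) Since all $\beta_r\iota_n$ vanish, $\varphi(w)=j(c)$ for some
$c\in H^{2n+a}(K_n)$. Write $\equiv$ for congruence modulo the images of the
operations in $\bar\cA$ of degree at most $a$. These operations lie in
$\sum_r\Sq^r\cA$, so $j$ kills their images. Write $\iota:=\iota_n$.

Since $a<n$, the class $c$ is a sum of classes $\psi\iota$ and of products
$\psi\iota\cdot\psi'\iota$ with $|\psi|+|\psi'|=a$. We remove the former by adding
$j(\psi\iota_m)$ to $\varphi$. By \eqref{cartan}, we then have
$c\equiv\iota\cdot\psi\iota$ for some $\psi\in\cA$ of degree $a$.

Cup products vanish on $\Sigma^a(K_n\times K_n)$. So (b) shows that $j$ kills the
reduced coproduct of $c$, which means
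\[
\iota\otimes\psi\iota+\psi\iota\otimes\iota\equiv0\quad\text{in }H^{2n+a}(K_n\wedge K_n).
\]
In degrees up to $2n+a$, the module $\tilde H^*(K_n\wedge K_n)$ is a shifted copy of
$\cA\otimes\cA$. Its quotient by the image of $\bar\cA$ is identified with $\cA$ by
$\psi\otimes\psi'\mapsto\chi(\psi)\psi'$. Hence $\chi(\psi)=\psi$.

In degrees $3$ and $7$, the conjugation permutes the admissible basis freely:
\[
\Sq^3\leftrightarrow\Sq^2\Sq^1,\qquad
\Sq^7\leftrightarrow\Sq^4\Sq^2\Sq^1,\qquad
\Sq^6\Sq^1\leftrightarrow\Sq^5\Sq^2 .
\]
So $\psi=\psi_1+\chi(\psi_1)$ for some $\psi_1$, and
$c\equiv\iota\cdot\psi_1\iota+\psi_1\iota\cdot\iota=0$.
\end{proof}

We can now express $q$ on $xL^n$ by characteristic numbers of $E$.

\begin{lemma}\label{formula}
Let $l\in L^n$, and let $\hat l\in H^n(E)$ be an extension. Then
\[
q(xl)=\sum_{r=b}^{2b}\int_Ez_b\,z_r\,\Sq^{n+b-r}\hat l .
\]
\end{lemma}

\begin{proof}
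We first work in a universal example. Let $A:=\Sigma^aK_n$, and let $\Phi$ be the
homotopy fiber of the map $\Sigma A\to K_{m+1}$ given by the suspension of $w$. Then
$\Phi$ is a bundle over $\Sigma A$ with fiber $K_m$, clutched by the addition
$A\times K_m\to K_m$. So
\[
\Phi/K_m\simeq\Sigma A\wedge(K_m)_+ .
\]
The connecting map $F^0(K_m)\to F^1(\Phi/K_m)$ sends $\varphi$ to the suspension of
$\varphi(w+\iota_m)-\varphi(\iota_m)$. By \ref{phi}, this difference is
$\varepsilon\,j(w\iota_m)$. Hence there is a map of cofiber sequences
\[
\begin{array}{ccccc}
K_m&\longrightarrow&\Phi&\longrightarrow&\Phi/K_m\\[1mm]
\big\downarrow\rlap{$\scriptstyle\varphi$}&&\big\downarrow\rlap{$\scriptstyle(c_r)$}&&
\big\downarrow\rlap{$\scriptstyle\varepsilon w\iota_m$}\\[1mm]
F&\longrightarrow&G&\longrightarrow&\Sigma^{N+1}\HH .
\end{array}
\]

Next we map $E$ to $\Phi$. Deform $p$ so that it collapses $D\times X$ to the base
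point. Let $C'$ be the mapping cone of
$(p,\hat l)\colon E_+\to S\wedge K_n=\Sigma A$. It maps to $C\wedge K_n$, and the
pullback of $\bt\otimes\iota_n$ is a map $C'\to K_{m+1}$ extending
$\Sigma A\to K_{m+1}$. Such an extension is the same as a lift $f\colon E\to\Phi$. On
the fiber $X$, the map $f$ is $xl\colon X\to K_m$. On the quotients it pulls $w\iota_m$
back to $\theta(l\cdot xl)$. Put $\hat c_r:=f^*c_r$ and $o:=\varepsilon xl^2$. We have
obtained a map of cofiber sequences from $X_+\to E_+\to B$ to the lower row, with
components $\varphi(xl)$, $(\hat c_r)$ and $\theta o$.

The classes $\hat c_r$ have degree at most $N$, so they extend uniquely to $\Gamma$.
The classes $\sum_r\Sq^r\hat c_r$ and $(\theta o)_\Gamma$ agree on $E$. Their difference
on the new cell is the element of $\pi_N\Sigma^N\HH$ that $j$ sends to
$\varphi(xl)\circ\rho$. So \ref{phi}\,(a) gives
\[
\sum_r\Sq^r\hat c_r+(\theta o)_\Gamma=q(xl)\,\omega .
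\]
On the other hand, \ref{sparse}\,(a) and \eqref{wu} give
\[
\sum_r\Sq^r(\bt\otimes\hat c_r\otimes U)
=\bt\otimes\theta o\otimes U+\delta^*z_b\otimes\hat c_b\otimes U .
\]
Applying $h^*$ and all three parts of \ref{evaluation}, we find
\[
q(xl)=\int_Xxo+\int_Ez_b\hat c_b .
\]
The first term is $\varepsilon\int_X\Sq^m(xl)$, which is zero by \ref{triviality}\,(a).

It remains to identify $\hat c_b$. The class $c_b$ is an extension of
$\Sq^{n+b}\iota_m$ to $\Phi$. As $\Sigma A\wedge K_m$ is $N$-connected, two such
extensions differ by a class from $\Sigma A$. Classes from $\Sigma A$ vanish on $E$,
since $p^*\theta=0$. So we may compute $\hat c_b$ from any extension.

The mapping cone of $\Phi_+\to\Sigma A$ has a canonical class $\bar v$, pulled back from
$K_{m+1}$. The class $\Sq^{n+b}\bar v$ vanishes on $\Sigma A$. It therefore comes from
$\Sigma\Phi_+$, and this provides an extension. In $C'$, the class $\bar v$ becomes the
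pullback of $\bt\otimes\iota_n$, and $H^*(E)$ injects into $H^{*+1}(C')$. The Cartan
formula and $\Sq^{n+b}\iota_n=0$ now give
\[
\hat c_b=\sum_{r=b}^{2b}z_r\,\Sq^{n+b-r}\hat l .\qedhere
\]
\end{proof}

\begin{proposition}\label{second}
The form $q$ vanishes on $xL^n$.
\end{proposition}

\begin{proof}
We evaluate the sum in \ref{formula}, starting with the term $r=2b$. Since
$i^*z_{2b}=\Sq^{a+1}x=0$, we have $z_{2b}=\theta c$ with $c\in H^a(X)$. Put
$y:=\Sq^bx=\chi^bx$. The term is $\int_Xc\,y\,\Sq^{n-b}l$. By \ref{wang}, it is a
multiple of
\[
\int_Xxy\,\Sq^{n-b}l=\int_X\chi^{n-b}(xy)\,l=\int_Xx\,\chi^{n-b}(y)\,l .
\]
The Adem relation for $\Sq^b\Sq^{n-b}$ writes $\chi^{n-b}\chi^b$ as a combination of
the operations $\chi^t\chi^{n-t}$ with $0\leq t\leq b/2$. These kill $x$, by
\ref{middle} for $t=0$ and by \ref{sparse}\,(c) for $t>0$. So the term vanishes.

Let $I$ be the sum of the remaining terms. We will show that
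\begin{equation}\label{goal}
I=\int_E\Sq^{m+1}(z_a\hat l),
\end{equation}
which is zero because $v_{m+1}=0$. By \eqref{wu}, the operations $\Sq^1$ and $\Sq^2$
can be moved from one factor to the other under $\int_E$. The identities for the
$z_r$ below follow from the Adem relations, \ref{sparse}\,(a) and instability.

\emph{The case $b=2$.} We have $\Sq^1z_2=z_3$ and $\Sq^1z_3=0$. Using
$\Sq^{n-1}=\Sq^1\Sq^{n-2}$, we get
\[
I=\int_E\bigl(z_2^2\,\Sq^n\hat l+z_2z_3\,\Sq^{n-1}\hat l\bigr)
=\int_E\bigl(z_2^2\,\Sq^n\hat l+z_3^2\,\Sq^{n-2}\hat l\bigr).
\]
The relation $\Sq^4\Sq^3=\Sq^5\Sq^2$ gives $\Sq^4z_3=z_2^2$, so $\Sq^5z_3=0$. Also
$\Sq^6z_3=z_3^2$. Since $m+1=n+4$, the Cartan formula gives \eqref{goal}.

\emph{The case $b=4$.} We have $z_5=0$ and
\[
\Sq^1z_4=0,\quad\Sq^2z_4=z_6,\quad\Sq^1z_6=z_7,\quad\Sq^2z_6=\Sq^1z_7=\Sq^2z_7=0 .
\]
The sum is
\[
I=\int_E\bigl(z_4^2\,\Sq^n\hat l+z_4z_6\,\Sq^{n-2}\hat l+z_4z_7\,\Sq^{n-3}\hat l\bigr).
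\]
Its third term vanishes, since $\Sq^{n-3}=\Sq^1\Sq^{n-4}$ and $\Sq^1(z_4z_7)=0$. As
$n\equiv4\pmod8$, we have
\[
\Sq^{n-2}=\Sq^2\Sq^{n-4}+\Sq^1\Sq^{n-4}\Sq^1,\qquad
\Sq^{n-4}\Sq^1=\Sq^2\Sq^1\Sq^{n-6}+\Sq^{n-3}.
\]
We also have $\Sq^2(z_4z_6)=z_6^2$, $\Sq^1(z_4z_6)=z_4z_7$ and
$\Sq^1\Sq^2(z_4z_7)=z_7^2$. Inserting these in the second term gives
\[
I=\int_E\bigl(z_4^2\,\Sq^n\hat l+z_6^2\,\Sq^{n-4}\hat l+z_7^2\,\Sq^{n-6}\hat l\bigr).
\]
Finally,
\[
\Sq^8z_7=\Sq^{11}z_4=z_4^2,\qquad\Sq^{10}z_7=\Sq^{13}z_4=0,\qquad
\Sq^{12}z_7=\Sq^{13}z_6=z_6^2 .
\]
So $\Sq^9$, $\Sq^{11}$ and $\Sq^{13}$ vanish on $z_7$, and $\Sq^{14}z_7=z_7^2$. Since
$m+1=n+8$, the Cartan formula gives \eqref{goal}.
\end{proof}

\subsection{Parallelizable manifolds}

We now drop the standing assumptions and combine the two computations.

\begin{theorem}\label{main}
Let $X$ be a simply connected finite H-space of dimension $N$. Assume one of the
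following:
\begin{enumerate}
\item $X$ is homotopy associative.
\item $H_*(X;\FF)$ is associative, and $N$ is not of the form $2^k-2$ with $k\geq8$.
\end{enumerate}
Then $X$ is homotopy equivalent to a closed parallelizable smooth manifold.
\end{theorem}

\begin{proof}
In both cases $H_*(X;\FF)$ is associative. The dimension is a sum of odd integers
that are at least $3$. So if $N<5$, then $X$ is equivalent to a point or to $S^3$. Let
$N\geq5$.

We apply \ref{surgery} to the framing from \ref{rho}. The signature of $X$ is zero,
since the ideal generated by one rational generator gives a Lagrangian. So we may
assume that $N=2m$ with $m$ odd and $N\notin\{6,14,30,62,126\}$, and we have to show
$\Arf(q)=0$. If $m<a$, then $H^m(X)=0$. The case $m=a$ has been excluded. So let $m>a$.

In case (a), we have $v_{m+1}=0$ because $\nu'$ is trivial. In case (b), the number
$m+1$ is not a power of $2$, so $v_{m+1}=0$ by \eqref{wu}. If
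$m+1\not\equiv b\pmod{2b}$, then $q$ vanishes on $L^m$ by \ref{first}. Otherwise
$n=m-a$ is even and positive. Then $q$ vanishes on $xL^n$, by \ref{second} if $n>a$, and
because $H^n(X)=0$ if $n<a$. By \ref{wang}\,(c), the form $q$ vanishes on a Lagrangian
in every case. Hence $X$ is equivalent to a closed stably parallelizable manifold $M$.

By \cite{BK}, such a manifold is parallelizable if $N\in\{1,3,7\}$, if $N$ is even and
the Euler characteristic is zero, or if $N$ is odd and $\frac12\dim H^*(M)$ is even. The
Euler characteristic of $X$ is zero, and $\dim H^*(X)$ is a power of $2$. The only
remaining possibility is $\dim H^*(X)=2$. Then $X$ is $2$-locally a sphere, and
$N\in\{3,7\}$ by \cite{Ad}.
\end{proof}

\begin{corollary}
Every homotopy associative finite H-space with torsion-free fundamental group is
homotopy equivalent to a closed parallelizable smooth manifold.
\end{corollary}

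\begin{proof}
Let $\tilde X$ be the universal cover of $X$, which is again a homotopy associative
H-space. Multiplying with loops that represent a basis of $\pi_1(X)$ gives an
equivalence $(S^1)^r\times\tilde X\to X$. So $\tilde X$ is simply connected with finitely
generated homology, and hence equivalent to a finite complex. Now apply \ref{main}\,(a).
\end{proof}

\subsection*{Conclusion}

Three cases of Browder's question are not treated here.

The first concerns H-spaces for which no multiplication has an associative mod~$2$
Pontryagin ring. We do not know whether there are any. Associativity of this ring
entered our proof through Theorem~\ref{lin} and through the equation $\partial^2=0$.

The second concerns the dimensions $2^k-2$ with $k\geq8$, when the multiplication is
associative in homology but not up to homotopy. Here the class $v_{m+1}$ of the
translation bundle might be nonzero. Proposition~\ref{first} shows that $X$ is smoothable
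whenever it vanishes.

The third concerns fundamental groups with torsion. There the surgery obstruction lies in
an $L$-group of the group ring, and a Lagrangian in mod~$2$ cohomology is not enough.

\begin{thebibliography}{BKNP04}
\small
\bibitem[Ada60]{Ad} J.~F.~Adams, On the non-existence of elements of Hopf invariant one,
\emph{Ann. of Math.} 72 (1960).
\bibitem[BJM84]{BJM} M.~G.~Barratt, J.~D.~S.~Jones, M.~E.~Mahowald, Relations amongst Toda
brackets and the Kervaire invariant in dimension 62, \emph{J. London Math. Soc.} 30 (1984).
\bibitem[BKNP04]{BKNP} T.~Bauer, N.~Kitchloo, D.~Notbohm, E.~K.~Pedersen, Finite loop spaces
are manifolds, \emph{Acta Math.} 192 (2004).
\bibitem[BK66]{BK} G.~E.~Bredon, A.~Kosinski, Vector fields on $\pi$-manifolds,
\emph{Ann. of Math.} 84 (1966).
\bibitem[Bro61]{Br61} W.~Browder, Torsion in H-spaces, \emph{Ann. of Math.} 74 (1961).
\bibitem[Bro62]{Br62} W.~Browder, Homotopy type of differentiable manifolds,
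\emph{Colloquium on Algebraic Topology}, Aarhus, 1962.
\bibitem[Bro69]{Br69} W.~Browder, The Kervaire invariant of framed manifolds and its
generalization, \emph{Ann. of Math.} 90 (1969).
\bibitem[Bro72]{Br72} W.~Browder, \emph{Surgery on simply-connected manifolds}, Springer, 1972.
\bibitem[BS62]{BS} W.~Browder, E.~Spanier, H-spaces and duality, \emph{Pacific J. Math.} 12 (1962).
\bibitem[BT63]{BT} W.~Browder, E.~Thomas, On the projective plane of an H-space,
\emph{Illinois J. Math.} 7 (1963).
\bibitem[Brn72]{Bro} E.~H.~Brown, Generalizations of the Kervaire invariant,
\emph{Ann. of Math.} 95 (1972).
\bibitem[BP66]{BP} E.~H.~Brown, F.~P.~Peterson, The Kervaire invariant of $(8k+2)$-manifolds,
\emph{Amer. J. Math.} 88 (1966).
\bibitem[CW88]{CW} S.~Cappell, S.~Weinberger, Which H-spaces are manifolds? I,
\emph{Topology} 27 (1988).
\bibitem[Che18]{Ch} F.~Cherubini, Synthetic G-jet-structures in modal homotopy type theory,
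arXiv:1806.05966.
\bibitem[Dav74]{Da} D.~M.~Davis, The antiautomorphism of the Steenrod algebra,
\emph{Proc. Amer. Math. Soc.} 44 (1974).
\bibitem[Got79]{Go} D.~H.~Gottlieb, Poincar\'e duality and fibrations,
\emph{Proc. Amer. Math. Soc.} 76 (1979).
\bibitem[Kle01]{Kl} J.~R.~Klein, The dualizing spectrum of a topological group,
\emph{Math. Ann.} 319 (2001).
\bibitem[Lin87]{Li} J.~P.~Lin, Steenrod connections and connectivity in H-spaces,
\emph{Mem. Amer. Math. Soc.} 68, no.~369 (1987).
\bibitem[LW89]{LW} J.~P.~Lin, F.~Williams, On 14-connected finite H-spaces,
\emph{Israel J. Math.} 66 (1989).
\bibitem[LWX24]{LWX} W.~Lin, G.~Wang, Z.~Xu, On the last Kervaire invariant problem,
arXiv:2412.10879.
\bibitem[MM65]{MM} J.~Milnor, J.~C.~Moore, On the structure of Hopf algebras,
\emph{Ann. of Math.} 81 (1965).
\bibitem[Ped78]{Pe} E.~K.~Pedersen, Smoothing H-spaces, \emph{Math. Scand.} 43 (1978).
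\bibitem[Spi67]{Sp} M.~Spivak, Spaces satisfying Poincar\'e duality, \emph{Topology} 6 (1967).
\bibitem[Tho63]{Th} E.~Thomas, Steenrod squares and H-spaces, \emph{Ann. of Math.} 77 (1963).
\bibitem[Zab70]{Za} A.~Zabrodsky, Homotopy associativity and finite CW complexes,
\emph{Topology} 9 (1970).
\end{thebibliography}

\end{document}
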